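# The complexity of the orientable genus on graphs of bounded treewidth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the orientable genus of an $n$-vertex graph of treewidth $k$ can be computed in time $n^{O(k^2)}$. Under the Exponential Time Hypothesis the exponent is optimal up to a constant factor, even for pathwidth. The problem is also W[$t$]-hard for every $t$. Thus the linear-time solvability of "the genus" on graphs of bounded treewidth, announced in 2008, cannot hold for the orientable genus unless that hypothesis fails. It does hold for the Euler genus, and we give a short proof of this.

## 1. Introduction

Let $g(G)$ be the orientable genus of a graph $G$, and let $\operatorname{eg}(G)$ be its Euler genus. Graphs are simple. Both parameters are additive over components, so we assume that $G$ is connected and has an edge. See [16] for background.

How hard is it to compute the genus of a graph of bounded treewidth? The question goes back to Robertson (see [11]). The usual dynamic programming does not apply directly. Both the degrees and the genus are unbounded, so the two sides of a small separator can interleave arbitrarily often around a separator vertex.

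### Previous results

Computing $g(G)$ is NP-hard (Thomassen [18]), while embeddability in a fixed surface can be tested in linear time (Mohar [14]). For treewidth $k$, the following is known.

- Gross [8] computes the orientable genus, and even the genus distribution, in quadratic time when $k$ and the maximum degree are both bounded.
- Kociumaka and Pilipczuk [12] decide whether $\operatorname{eg}(G)\le h$ in time $2^{O((k+h)\log(k+h))}n$.
- In an extended abstract, Kawarabayashi, Mohar and Reed [11] announced a linear-time algorithm for the genus of graphs of bounded treewidth. This statement is also quoted in work on orientable embeddings [8, 10].

We know of no earlier hardness result for the genus parameterized by treewidth.

### New results

**Theorem 1.** Given an $n$-vertex graph $G$ of treewidth $k$, one can compute $g(G)$ and an orientable embedding of that genus in time $n^{O(k^2)}$.

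**Theorem 2.**

(a) Assume the Exponential Time Hypothesis (ETH). There is an $\varepsilon>0$ such that, for every sufficiently large fixed $k$, no algorithm computes $g(G)$ on graphs of pathwidth at most $k$ in time $O(n^{\varepsilon k^2})$.

(b) Deciding whether $g(G)\le g_0$, for given $G$ and $g_0$, is XNLP-hard parameterized by pathwidth, and hence W[$t$]-hard for every $t$. Parameterized by treewidth it is XALP-hard, even on graphs that become planar after deleting three vertices.

So under ETH the optimal exponent is $\Theta(k^2)$. We neither use nor examine the argument of [11], but Theorem 2(a) shows that its conclusion cannot apply to the orientable genus unless ETH fails. To show that orientability is the source of the difficulty, we also prove the Euler genus version with an explicit bound. The qualitative statement should be credited to [11].

**Theorem 3.** The Euler genus of an $n$-vertex graph of treewidth $k\ge2$ can be computed in time $2^{O(k^2\log k)}n$.

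### Method and credits

Decker, Glover and Huneke [7] showed that the genus of a two-vertex amalgamation depends on whether the two terminals alternate on a face. Mohar and Škoda [15] studied this alternation by recording the cyclic word of terminal labels on the boundary of a piece and counting its *label transitions*. We apply their idea to any number of terminals, and count the transitions $u\to v$ separately for each ordered pair.

The main step is an exchange lemma: three transitions of the same type can be re-spliced cyclically at no cost. Its smallest case corresponds to the torus embedding of a 3-alternating graph in [15]. It implies that only $2^{O(k^2)}$ partial solutions are needed for each matrix of transition counts. The lower bound shows that these matrices can encode $\Theta(k^2)$ independent integers.

We use Stahl's formalism of permutation-partition pairs [17]. The selection of partial solutions follows the rank-based approach of Bodlaender, Cygan, Kratsch and Nederlof [4]. That orientable and nonorientable embeddings behave differently under amalgamation was discovered by Archdeacon [1].

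## 2. Systems of cyclic words

Permutations are composed from right to left. We write $\operatorname{cyc}(\pi)$ for the number of cycles of $\pi$, including fixed points, and call $\pi$ *cyclic* if $\operatorname{cyc}(\pi)=1$. The permutation $\pi\setminus b$ is obtained by deleting $b$ from its cycle. The symbol $[P]$ is 1 if $P$ holds and 0 otherwise. We use three elementary facts.

**(F1)** Multiplying $\pi$ by a transposition $(a\,b)$ splits a cycle into two, separating $a$ from $b$, if $a$ and $b$ are in the same cycle. Otherwise it merges their cycles.

**(F2)** If $\sigma(b)=b$, then
$$\operatorname{cyc}(\sigma\pi)=\operatorname{cyc}(\pi\sigma)=\operatorname{cyc}\big((\sigma\setminus b)(\pi\setminus b)\big)+[\pi(b)=b].$$

**(F3)** If $\pi$ is cyclic and $\zeta$ is a 3-cycle on its domain, then at least two of $\pi,\zeta\pi,\zeta^2\pi$ are cyclic. The same holds for multiplication on the right.

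To see (F3), let $\zeta$ move $a,b,d$. The permutation $(a\,b)\pi$ has two cycles, which separate $a$ from $b$. By (F1), one of $(a\,d)(a\,b)\pi$ and $(b\,d)(a\,b)\pi$ is cyclic.

A *system* $W=(L,\varphi,c)$ consists of a finite set $L$ of *letters*, a permutation $\varphi$ of $L$, and a colouring $c$ of $L$. We view the cycles of $\varphi$ as cyclic words. The *transition* at a letter $z$ is the pair $(z,\varphi z)$. The *type* of this transition, and of $z$, is $(c(z),c(\varphi z))$.

A *rotation* of $W$ is a permutation $\sigma$ of $L$ whose cycles are exactly the nonempty colour classes. Put
$$\Phi(W)=\max\{\operatorname{cyc}(\sigma\varphi):\sigma\text{ is a rotation of }W\}.$$
The sum $W+U$ is the disjoint union of two systems, which may share colours.

For an edge set $E$, let $W(E)$ have one two-letter word coloured $(uv)$ for each edge $uv$. The rotations of $W(E(G))$ are the rotation systems of $G$, and the cycles of $\sigma\varphi$ are the faces. Hence
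$$2g(G)=2-|V(G)|+|E(G)|-\Phi(W(E(G))).\tag{1}$$

**Lemma 4 (exchange).** Let $W=(L,\varphi,c)$, and let $\zeta$ be a 3-cycle on three letters of the same type $(u,v)$, where $u\ne v$. Put $W'=(L,\varphi\zeta,c)$. Then every letter has the same type in $W'$ as in $W$, and $\Phi(W'+U)=\Phi(W+U)$ for every $U$.

*Proof.* The statement about types is clear. For the rest we may absorb $U$ into $W$. Let $\sigma$ be an optimal rotation of $W$. For $\xi\in\{1,\zeta,\zeta^2\}$ put
$$\sigma_\xi=\xi^{-1}\cdot\sigma\cdot(\varphi\,\xi\zeta^{-1}\varphi^{-1}).$$
Then $\sigma_\xi\varphi\zeta=\xi^{-1}(\sigma\varphi)\xi$, which has $\Phi(W)$ cycles.

The left factor of $\sigma_\xi$ moves only letters of colour $u$, and the right factor moves only letters of colour $v$. As $\xi$ varies, each of these factors runs through the powers of a 3-cycle. By (F3), at most one $\xi$ makes $\sigma_\xi$ non-cyclic on colour $u$, and at most one does so on colour $v$. So some $\sigma_\xi$ is a rotation, and $\Phi(W')\ge\Phi(W)$. Applying this to $W'$ and $\zeta^{-1}$ gives equality. ∎

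We next describe how to fix one value of a rotation. This is the standard Walkup reduction (see [17]). An *$x$-pair* of $W$ is an ordered pair $(a,b)$ of distinct letters of colour $x$, or the pair $(b,b)$ if $b$ is the only such letter. Let $W^{ab}$ be the system on $L-b$ with permutation $\varphi^{ab}=((a\,b)\varphi)\setminus b$, where $(b\,b)$ means the identity.

The map $\sigma\mapsto\sigma\setminus b$ is a bijection from the rotations of $W$ with $\sigma(a)=b$ to the rotations of $W^{ab}$. For such $\sigma$, the permutation $\sigma\cdot(a\,b)$ fixes $b$ and agrees with $\sigma\setminus b$ elsewhere. So (F2) gives
$$\operatorname{cyc}(\sigma\varphi)=\operatorname{cyc}\big((\sigma\setminus b)\varphi^{ab}\big)+[\varphi(b)=a].\tag{2}$$
Applying this to $W+U$ proves the following.

**Lemma 5.** If the colour $x$ occurs in $W$ but not in $U$, then
$$\Phi(W+U)=\max_{(a,b)}\big([\varphi(b)=a]+\Phi(W^{ab}+U)\big),$$
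where the maximum is over the $x$-pairs of $W$.

Transitions of type $(x,x)$ are not covered by Lemma 4, but they can be removed.

**Lemma 6.** Suppose that $b$ has type $(x,x)$ and that $W$ has another letter of colour $x$. Let $W\setminus b$ be the system with permutation $\varphi\setminus b$. Then, for every $U$,
$$\Phi(W+U)=[\varphi(b)\ne b]+\Phi((W\setminus b)+U).$$

*Proof.* Absorb $U$ into $W$. No rotation of $W$ fixes $b$, and $\sigma\mapsto\sigma\setminus b$ maps the rotations of $W$ onto those of $W\setminus b$. If $\varphi(b)=b$, the claim follows from (F2).

Let $\varphi(b)=a\ne b$. Then $W\setminus b=W^{ab}$, so (2) gives "$\ge$". Conversely, let $\sigma$ be any rotation and put $a'=\sigma^{-1}(b)$. Both $\sigma_0=\sigma\cdot(a'\,b)$ and $\varphi_0=(a\,b)\varphi$ fix $b$, and $\sigma\varphi$ is conjugate to $(a'\,b)(a\,b)\varphi_0\sigma_0$. Since $\varphi_0\sigma_0$ fixes $b$, multiplying it by $(a\,b)$ loses a cycle. The further factor $(a'\,b)$ gains at most one. Therefore
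$$\operatorname{cyc}(\sigma\varphi)\le\operatorname{cyc}(\varphi_0\sigma_0)=1+\operatorname{cyc}\big((\sigma\setminus b)(\varphi\setminus b)\big).\qquad∎$$

## 3. The algorithm

A *table* $\mathcal F$ is a finite nonempty set of pairs $(W,w)$, where $W$ is a system and $w$ is an integer weight. Put
$$\mathcal F(U)=\max_{(W,w)\in\mathcal F}\big(w+\Phi(W+U)\big).$$

**Lemma 7 (compression).** Suppose that the systems in $\mathcal F$ have at most $\ell$ letters and use colours from a common set of size $t$. One can compute a table $\mathcal F'$ with at most $(16(\ell+1))^{t^2}$ entries such that $\mathcal F'(U)=\mathcal F(U)$ for all $U$. The time is polynomial in the input size and $2^{t^2}$. The table $\mathcal F'$ is obtained by applying Lemma 6 to entries and discarding entries.

*Proof.* Apply Lemma 6 exhaustively to each entry, adding $[\varphi(b)\ne b]$ to the weight each time. Each system now has at most one letter of each type $(v,v)$.

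Group the entries by the matrix $(M_{uv})$, where $M_{uv}$ is the number of letters of type $(u,v)$. There are at most $(\ell+1)^{t^2}$ groups. We reduce each group to at most $16^{t^2}$ entries.

Fix a group. After renaming letters, its systems have a common letter set $L=\bigsqcup L_{uv}$, where $L_{uv}$ is the set of letters of type $(u,v)$. Put
$$I_v=\bigcup_uL_{uv},\qquad O_v=\bigcup_uL_{vu}.$$
Thus $O_v$ is the set of letters of colour $v$. Below, $v$ ranges over the colours with $O_v\neq\emptyset$. A system with these types is the same thing as a family of bijections $\varphi_v:I_v\to O_v$. We denote the system by its permutation $\varphi$.

**Step 1: symmetry.** Define the products of alternating groups
$$\Gamma_v^-=\prod_u\operatorname{Alt}(L_{uv}),\qquad\Gamma_v^+=\prod_u\operatorname{Alt}(L_{vu}).$$
Choose $\alpha_v\in\Gamma_v^-$ and $\beta_v\in\Gamma_v^+$ independently for every $v$, and put $\varphi'_v=\beta_v\varphi_v\alpha_v$. We claim that
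$$\Phi(\varphi'+U)=\Phi(\varphi+U)\quad\text{for all }U.\tag{3}$$

Indeed, $\varphi'=\beta\varphi\alpha$, where $\alpha=\prod\alpha_v$ and $\beta=\prod\beta_v$ lie in $\prod_{u,v}\operatorname{Alt}(L_{uv})$. Conjugation by the colour-preserving permutation $\beta$ identifies $\varphi'$ with $\varphi\alpha\beta$. Since $|L_{vv}|\le1$, the permutation $\alpha\beta$ is a product of 3-cycles, each inside a set $L_{uv}$ with $u\ne v$. Lemma 4 now gives (3).

**Step 2: a short vector for each system.** Let $\Lambda(X)$ be the exterior algebra of $\mathbb Q^X$, with its standard orthonormal basis $(e_J)_{J\subseteq X}$. A bijection $\pi$ induces a linear map $\Lambda\pi$ of exterior algebras. Let $P_v^-$ and $P_v^+$ be the averages of the actions of $\Gamma_v^-$ on $\Lambda(I_v)$ and of $\Gamma_v^+$ on $\Lambda(O_v)$. They are the orthogonal projections onto the invariant subspaces. Define
$$f_v(\varphi)=P_v^+\,(\Lambda\varphi_v)\,P_v^-.$$

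For $X=\{1,\dots,s\}$ with $s\ge1$, the $\operatorname{Alt}(X)$-invariant subspace of $\Lambda(X)$ is spanned by
$$1,\qquad e_1+\dots+e_s,\qquad(e_2-e_1)\wedge\dots\wedge(e_s-e_1),\qquad e_1\wedge\dots\wedge e_s.\tag{4}$$
These vectors are invariant. For the third, note that it spans the top exterior power of the sum-zero hyperplane, on which a permutation acts by its sign.

For $s\le2$ the vectors (4) span all of $\Lambda(X)$. Let $s\ge3$. If $2\le|J|\le s-2$, the product of a transposition inside $J$ and one outside $J$ negates $e_J$, so the average of $e_J$ is zero. For $j\in\{0,1,s-1,s\}$, the group is transitive on $j$-subsets, so the invariants of degree $j$ have dimension at most one. This proves the assertion about (4).

Now $\Lambda(I_v)\cong\bigotimes_u\Lambda(L_{uv})$. Taking wedge products of the vectors (4) gives a list of at most $4^t$ vectors $\omega$ spanning the image of $P_v^-$. In the same way we get at most $4^t$ vectors $\omega'$ spanning the image of $P_v^+$. Put
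$$F_v(\varphi)=\big(\langle\omega',(\Lambda\varphi_v)\omega\rangle\big)_{\omega,\omega'},\qquad F(\varphi)=\bigotimes_vF_v(\varphi).$$
The linear map $R\mapsto(\langle\omega',R\omega\rangle)_{\omega,\omega'}$ is injective on operators satisfying $R=P_v^+RP_v^-$, and it sends $f_v(\varphi)$ to $F_v(\varphi)$. Hence $f_v(\varphi)$ is a fixed linear function of $F_v(\varphi)$.

Each $\omega$ and $\omega'$ is a wedge of explicit vectors with entries $0,\pm1$. So each coordinate of $F_v(\varphi)$ is either zero, when the degrees differ, or a determinant of inner products of order at most $\ell$. Thus $F(\varphi)$ has at most $16^{t^2}$ integer coordinates, each computable in polynomial time.

**Step 3: selection.** Scan the entries of the group in order of non-increasing weight. Keep an entry if its vector $F$ is outside the span of the vectors already kept. This is done by Gaussian elimination over $\mathbb Q$. For every entry $(\varphi,w)$, the vector $F(\varphi)$ is then a linear combination of the vectors of kept entries of weight at least $w$.

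**Step 4: correctness.** Fix an entry $(\varphi,w)$, a system $U$ with permutation $\varphi_U$, and an optimal rotation $\sigma$ of $\varphi+U$. Let $s_v$ be the cyclic permutation that $\sigma$ induces on $O_v$ by skipping the letters of $U$. Put
$$\chi_v=(s_v\varphi_v)^{-1}:O_v\to I_v.$$
Call a system $\varphi'$ on $L$ with the given types *good* if $\chi_v\varphi'_v$ is cyclic for every $v$. The system $\varphi$ is good.

*If $\varphi'$ is good, then $\Phi(\varphi'+U)\ge\Phi(\varphi+U)$.* To see this, extend $\varphi\varphi'^{-1}$ by the identity on $U$ and put $\sigma'=\sigma\varphi\varphi'^{-1}$. Then $\sigma'$ preserves colours, and
$$\sigma'(\varphi'\sqcup\varphi_U)=\sigma(\varphi\sqcup\varphi_U).$$
Since $\sigma'$ agrees with $\sigma$ on the letters of $U$, every cycle of $\sigma'$ of colour $v$ meets $O_v$. The permutation that $\sigma'$ induces on $O_v$ is $s_v\varphi_v\varphi_v'^{-1}=(\varphi'_v\chi_v)^{-1}$, which is cyclic. So $\sigma'$ is a rotation, as required.

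For a permutation $\pi$ of an $r$-element set, where $r\ge1$,
$$\sum_j(-z)^j\operatorname{tr}\Lambda^j\pi=\det(1-z\pi)=\prod_{\text{cycles }C\text{ of }\pi}(1-z^{|C|}).$$
Differentiating at $z=1$ gives
$$[\pi\text{ is cyclic}]=-\frac1r\sum_j(-1)^j\,j\operatorname{tr}\Lambda^j\pi,\tag{5}$$
which is linear in $\Lambda\pi$.

For a system $\psi$ in the group, let $p_v(\psi)$ be the probability that $\chi_v\beta_v\psi_v\alpha_v$ is cyclic, where $\alpha_v\in\Gamma_v^-$ and $\beta_v\in\Gamma_v^+$ are uniform and independent. By (5), $p_v(\psi)$ is a linear function of $f_v(\psi)$, and hence of $F_v(\psi)$. Therefore $p(\psi)=\prod_vp_v(\psi)$ is a linear function of $F(\psi)$.

Since $\varphi$ is good, $p(\varphi)>0$. By Step 3, some kept entry $(\psi,w')$ with $w'\ge w$ has $p(\psi)\ne0$. So there are $\alpha_v,\beta_v$ for which the system $(\beta_v\psi_v\alpha_v)_v$ is good. By (3),
$$w'+\Phi(\psi+U)\ge w+\Phi(\varphi+U).\qquad∎$$

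### Proof of Theorem 1

Compute a tree decomposition with bags of size at most $t=2k+2$ in time $2^{O(k)}n$ [13]. Convert it to a nice decomposition with introduce-edge nodes and with empty root and leaf bags [6, Chapter 7]. Let $m=|E(G)|$.

For a node $i$, let $E_i$ be the set of edges introduced in its subtree, and let $Z_i$ be the set of vertices forgotten in its subtree. We compute a table $\mathcal F_i$ whose systems have at most $2|E_i|$ letters, all coloured by vertices of the bag of $i$, such that
$$\mathcal F_i(U)=\Phi(W(E_i)+U)\quad\text{whenever }U\text{ has no colour in }Z_i.\tag{6}$$
After each operation below we apply Lemma 7.

- **Leaf.** Take the empty system with weight 0.
- **Introduce a vertex.** Keep the table.
- **Introduce an edge $uv$.** Add the word $(uv)$ to every system.
- **Join.** Take all pairs $(W_1+W_2,\,w_1+w_2)$ from the tables of the two children. A vertex forgotten on one side is not in the bag and is not incident with an edge of the other side. So (6) follows by applying it to the two children in turn.
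- **Forget $x$.** Replace every entry $(W,w)$ in which $x$ occurs by the entries $(W^{ab},\,w+[\varphi(b)=a])$, for all its $x$-pairs, and then compress. Repeat until $x$ no longer occurs. Each round lowers the maximum number of letters of colour $x$, so there are at most $2m$ rounds. Lemma 5 gives (6).

A compressed table has at most $(16(2m+1))^{t^2}=n^{O(k^2)}$ entries. A single operation at most squares this bound or multiplies it by $4m^2$. So the total time is $n^{O(k^2)}$.

At the root all systems are empty. The largest weight is $\Phi(W(E(G)))$, and (1) gives $g(G)$.

To obtain an embedding, trace an optimal entry back and reinsert the deleted letters into the rotation. To undo $W\to W^{ab}$, insert $b$ directly after $a$, or as a fixed point if $a=b$. To undo the case $\varphi(b)=b$ of Lemma 6, insert $b$ anywhere in the cycle of its colour. By (2) and (F2), the number of faces obtained equals the weight. ∎

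## 4. The lower bounds

We attach wheels to a set of terminals along prescribed words. In an embedding with the largest conceivable number of faces, each wheel is rigid up to reflection, and its transitions must cancel against opposite transitions. This encodes a partition problem.

We need a classical fact (see Bertram [2]), which also follows from (F3).

**Lemma 8.** For every even permutation $\kappa$ of a nonempty finite set there is a cyclic $\theta$ such that $\kappa\theta$ is cyclic.

*Proof.* This is clear for the identity. Suppose $\theta$ works for $\kappa$, and let $\zeta$ be a 3-cycle. By (F3), each of $\xi\theta$ and $\kappa\zeta\xi\theta=(\kappa\zeta\xi\kappa^{-1})\kappa\theta$ is cyclic for at least two of the three powers $\xi$ of $\zeta$. So some $\xi\theta$ works for $\kappa\zeta$. The 3-cycles generate the alternating group. ∎

### The construction

Let $A$ and $B$ be disjoint nonempty finite sets, and let $\mathbf w_1,\dots,\mathbf w_p\in\mathbb Z_{\ge0}^{A\times B}$ be nonzero vectors. Assume:

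- **(C1)** every element of $A\cup B$ occurs in a pair $(a,b)$ at which some $\mathbf w_i$ is positive;
- **(C2)** $p+|A|+|B|$ is even.

Call the vectors *balanced* if $\sum_i\epsilon_i\mathbf w_i=0$ for some signs $\epsilon_i\in\{+1,-1\}$. Let $S$ be the sum of all their entries.

Take two new colours $x$ and $y$. For each $i$, form a cyclic word by concatenating $\mathbf w_i(a,b)$ consecutive copies of the *block* $x\,a\,b\,y$, for each $(a,b)$ in turn. These $p$ words form a system $(L,\varphi,c)$ with $4S$ letters. Every word has length at least 4, and any three consecutive letters have distinct colours.

The graph $G$ has the following vertices:

- a *terminal* for each colour in $A\cup B\cup\{x,y\}$;
- a *centre* $o_i$ for each word;
- a *rim vertex* $r_z$ for each letter $z$.

For each letter $z$ of word $i$, join $r_z$ to
$$o_i,\qquad r_{\varphi z},\qquad c(z),\qquad c(\varphi z).$$
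The graph is simple and connected, with $4S+p+|A|+|B|+2$ vertices and $16S$ edges. Deleting the terminals leaves $p$ disjoint wheels, each of pathwidth 3. So the pathwidth of $G$ is at most $|A|+|B|+5$.

**Lemma 9.** Put $g_0=S-(p+|A|+|B|)/2$. Then $g(G)\ge g_0$, with equality if and only if the vectors are balanced.

*Proof.* **Counting faces.** The terminals and centres form an independent set, and the rims have length at least 4. So every triangle consists of a rim edge and a centre or terminal. There are therefore exactly two triangles for each letter $z$. With $z$ in word $i$, we give them the reference orientations
$$o_i\to r_z\to r_{\varphi^{-1}z}\to o_i,\qquad c(z)\to r_{\varphi^{-1}z}\to r_z\to c(z).\tag{7}$$

Consider a cellular orientable embedding with $f$ faces, of which $f_3$ have length 3. No face is shorter. A triangle bounds at most one face, since otherwise its vertices would have degree 2. So $f_3\le8S$, and
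$$32S=2|E(G)|\ge4f-f_3\ge4f-8S.$$
Thus $f\le10S$, and Euler's formula gives $g(G)\ge g_0$. An embedding has genus $g_0$ exactly when all $8S$ triangles are faces and all other faces have length 4.

**Equality implies balance.** Take an embedding of genus $g_0$. Its oriented facial walks use each directed edge exactly once. The triangles of word $i$ are connected through shared edges, and the orientations (7) traverse each shared edge in opposite directions. So either all triangles of word $i$ have the orientation (7), or all have the reverse one. Put $\epsilon_i=+1$ or $\epsilon_i=-1$ accordingly.

The directed edges not used by triangles form one path for each letter $z$:
$$c(z)\to r_z\to c(\varphi z)\ \text{ if }\epsilon_i=+1,\qquad c(\varphi z)\to r_z\to c(z)\ \text{ if }\epsilon_i=-1.\tag{8}$$
Every face of length 4 consists of two such paths, joining the same two terminals in opposite directions. For $(a,b)\in A\times B$, the number of paths from $a$ to $b$ is $\sum_{\epsilon_i=+1}\mathbf w_i(a,b)$. The number from $b$ to $a$ is $\sum_{\epsilon_i=-1}\mathbf w_i(a,b)$. These numbers are equal, so the vectors are balanced.

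**Balance implies equality.** Fix balancing signs, and call words, blocks and transitions *positive* or *negative* accordingly. Orient the triangles of positive words as in (7), and those of negative words in reverse. We will match each positive transition with a negative transition of the same type. The two corresponding paths (8) then form a directed 4-cycle.

These triangles and 4-cycles use each directed edge exactly once. They are the faces of a rotation system provided that, at every vertex, their corners link all incident edges into a single cycle. This is automatic at centres and rim vertices.

At a terminal $v$, each letter of colour $v$ contributes two edges, which are linked by a triangle. Matching $(z,\varphi z)$ with $(z',\varphi z')$ links $z$ to $z'$ at the terminal $c(z)$, and links $\varphi z$ to $\varphi z'$ at the terminal $c(\varphi z)$. We must choose the matching so that these links connect all letters of each colour.

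By balance, we can index both the positive blocks and the negative blocks by one set $J$, so that the two blocks with index $j$ have the same pair $(a,b)$. Let $\pi_+$ and $\pi_-$ be the permutations of $J$ that give the next block in the positive and negative words, respectively. Then
$$\operatorname{cyc}(\pi_+)+\operatorname{cyc}(\pi_-)=p.$$
Choose a permutation $\rho$ of $J$ whose cycles are the classes of indices with the same $a$. Choose $\tau$ whose cycles are the classes with the same $b$. By (C1), $\operatorname{cyc}(\rho)=|A|$ and $\operatorname{cyc}(\tau)=|B|$.

Each block has four transitions, the last of which leads into the next block. For a permutation $\eta$ of $J$, chosen below, match them as follows.

| Transition of positive block $j$ | $xa$ | $ab$ | $by$ | $yx$ |
|---|---|---|---|---|
| Index of the negative block supplying its partner | $\rho(j)$ | $j$ | $\tau(j)$ | $\eta(j)$ |

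Matched transitions have the same type. We now follow two links at a time, from a positive letter through a negative letter to a positive letter.

- At $a\in A$, this leads from block $j$ to block $\rho(j)$. So all letters of colour $a$ are connected.
- At $b\in B$, it leads from $j$ to $\tau(j)$. So all letters of colour $b$ are connected.
- At $y$, it leads from $j$ to $\tau^{-1}\eta(j)$.
- At $x$, it leads from $\pi_+(j)$, through the negative block $\pi_-\eta(j)$, to $\rho^{-1}\pi_-\eta(j)$.

It remains to make both $\tau^{-1}\eta$ and $\pi_+^{-1}\rho^{-1}\pi_-\eta$ cyclic. The permutation $\kappa=\pi_+^{-1}\rho^{-1}\pi_-\tau$ has sign $(-1)^{4|J|-p-|A|-|B|}$, so it is even by (C2). Take $\theta$ from Lemma 8 and put $\eta=\tau\theta$. The two permutations become $\theta$ and $\kappa\theta$, and both are cyclic.

The resulting embedding has $10S$ faces, and hence genus $g_0$. ∎

### Proof of Theorem 2(a)

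By ETH and the sparsification lemma [9], there is a $\delta>0$ such that 3-SAT cannot be solved in time $O(2^{\delta h})$, where $h$ is the number of variables plus the number of clauses. Fix $k\ge12$ and put $q=\lfloor(k-5)/2\rfloor\ge k/4$.

Given a formula with no empty clause, we use the textbook encoding into Subset Sum. There is one coordinate for each variable and one for each clause. Each literal gives the 0/1 vector that marks its variable and the clauses containing it. Each clause gives two copies of its unit vector. The target is 1 at each variable and 3 at each clause. Some subfamily of these $2h$ nonzero vectors sums to the target if and only if the formula is satisfiable. In each coordinate, the sum of all the vectors is at most 5 and at least the target.

Let $|A|=|B|=q$. Split the coordinates into $q^2$ groups of size at most $\lceil h/q^2\rceil$, and read each group as an integer in base 6. No carries occur, so we get an equivalent instance in $\mathbb Z_{\ge0}^{A\times B}$. Let $\mathbf s$ be the sum of its vectors, let $\mathbf t\le\mathbf s$ be its target, and let $\mathbf 1$ be the all-ones vector. Add the two vectors
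$$\mathbf s+\mathbf t+\mathbf 1\qquad\text{and}\qquad2\mathbf s-\mathbf t+\mathbf 1.$$
Their sum exceeds $\mathbf s$, so any balancing gives them opposite signs. Such a choice of signs balances exactly when the old vectors that have the sign of $2\mathbf s-\mathbf t+\mathbf 1$ sum to $\mathbf t$. So the $p=2h+2$ vectors are balanced if and only if the formula is satisfiable.

Conditions (C1) and (C2) hold, and $S\le4q^2\,6^{\lceil h/q^2\rceil}$. The graph $G$ has pathwidth at most $2q+5\le k$ and has $n=O_k(6^{h/q^2})$ vertices. By Lemma 9, an $O(n^{\varepsilon k^2})$-time genus algorithm would decide satisfiability in time
$$O_k\big(h^{O(1)}6^{O(h/q^2)}+6^{16\varepsilon h}\big),$$
where the first term accounts for constructing $G$. If $6^{16\varepsilon}<2^\delta$ and $k$ is sufficiently large, this is a contradiction. ∎

### Proof of Theorem 2(b)

In Circulating Orientation we are given a graph $H$ with positive integer edge weights in unary. We must decide whether $H$ has an orientation in which incoming and outgoing weight are equal at every vertex. This problem is XNLP-complete parameterized by pathwidth, and XNLP-hardness implies W[$t$]-hardness for all $t$ [3]. It is XALP-complete on planar graphs parameterized by outerplanarity [5]. Outerplanarity $r$ implies treewidth at most $3r-1$.

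Delete the isolated vertices of $H$. We may assume that $|V(H)|+|E(H)|$ is odd. Otherwise, add a component consisting of two triangles that share a vertex, with unit weights. This does not change the answer.

Subdivide each edge once, giving both halves its weight. The resulting instance $H'$ is equivalent and bipartite. It has an even number of edges and an odd number of vertices.

Put $A=\{a\}$ and $B=V(H')$. For each edge $uv$ of $H'$, take the vector that equals the weight of $uv$ at $(a,u)$ and $(a,v)$ and is zero elsewhere. Conditions (C1) and (C2) hold. Interpret the sign $+1$ as directing an edge away from its end in $V(H)$. Then balancing signs are exactly circulating orientations. By Lemma 9, the instance is positive if and only if $g(G)\le g_0$.

Take a path or tree decomposition of $H$. For each edge of $H$, choose a bag containing its ends and insert a sequence of copies of that bag. Add the subdivision vertex to these copies, together with the successive bags of width-3 path decompositions of its two wheels. Finally add $x,y,a$ to all bags. This is a path or tree decomposition of $G$, and the width has grown by at most 8. Since the weights are unary, the construction needs only logarithmic space.

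Finally, $G-\{x,y,a\}$ is obtained from $H'$ by replacing each edge $uv$ with a wheel, where $u$ and $v$ are attached within two disjoint intervals of the rim. It is therefore planar whenever $H$ is planar. ∎

## 5. The Euler genus

When the surface need not be orientable, two transitions between the same terminals can cancel regardless of their directions. This keeps the systems small.

A *flag system* $W$ is a finite coloured set of *flags* with two perfect matchings $\lambda$ and $\alpha$, where $\lambda$ preserves colours. A *closure* is a colour-preserving perfect matching $\mu$ such that the multigraph $\lambda\cup\mu$ is a single cycle on each nonempty colour class. Its *faces* are the cycles of $\alpha\cup\mu$. Let $\Psi(W)$ be the maximum number of faces of a closure.

For a graph $G$, give each edge four flags, one for each choice of an end and a side, coloured by the end. Let $\lambda$ pair the flags at the same end, and let $\alpha$ pair those on the same side. This is the standard flag encoding of maps, and closures describe all cellular embeddings of $G$, orientable or not. Hence
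$$\operatorname{eg}(G)=2-|V(G)|+|E(G)|-\Psi(W).$$

For distinct flags $a,b$ of the same colour, define $W^{ab}$ as follows. Delete $a$ and $b$. Match $\lambda(a)$ with $\lambda(b)$ in $\lambda$, unless $\lambda(a)=b$, and do the same for $\alpha$.

Suppose that $\lambda(a)\ne b$, or that $a,b$ are the only flags of their colour in $W+U$. Then the closures of $W+U$ that contain $ab$ correspond bijectively to the closures of $W^{ab}+U$. The number of faces drops by $[\alpha(a)=b]$.

**Lemma 10.** If $W$ uses at most $t$ colours and has more than $2t^2$ $\alpha$-edges, then for every $U$,
$$\Psi(W+U)=\max_{a,b}\big([\alpha(a)=b]+\Psi(W^{ab}+U)\big).$$
The maximum is over distinct flags $a,b$ of $W$ that have the same colour and satisfy $\lambda(a)\ne b$.

*Proof.* It suffices to modify an optimal closure $\mu$ of $W+U$ so that it contains such a pair and loses no faces. To *switch at $a,b$* means to replace the edges $a\mu(a)$ and $b\mu(b)$ by $ab$ and $\mu(a)\mu(b)$. Since $2t^2\ge t+4\binom t2$, one of the following cases occurs.

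*Case 1: $W$ has five $\alpha$-edges between two distinct colours $u$ and $v$.* Consider the bipartitions of the even cycles of $\lambda\cup\mu$ at $u$ and at $v$. Among the five edges there are two, $ab$ and $a'b'$, such that $a,a'$ are in the same part at $u$ and $b,b'$ are in the same part at $v$. In particular $\lambda(a)\ne a'$.

Switch at $a,a'$ and at $b,b'$. Each switch reverses a segment of its cycle, so we still have a closure. At most two old faces are affected. They are replaced by the face $abb'a'$ and at least one other face.

*Case 2: $W$ has two $\alpha$-edges inside one colour $x$.* Let $ab$ be one of them, and let $d$ be a flag of the other.

Suppose $\lambda(a)=b$. The path $\mu(a),a,b,\mu(b)$ lies in both $\lambda\cup\mu$ and $\alpha\cup\mu$. Replace it by a single $\mu$-edge, and reinsert $a,b$ into the $\mu$-edge at $d$. Neither cycle count changes, and the new closure contains $ad$.

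Suppose $\lambda(a)\ne b$. If $ab\in\mu$ we are done. Otherwise switch at $a,b$, which gains a face. If the cycle of colour $x$ splits into two, each part contains a $\mu$-edge other than $ab$, because $\lambda(a)\neq b$. Exchanging the ends of two such edges, one from each part, merges the parts and loses at most one face. ∎

### Proof of Theorem 3

Run the dynamic program of Section 3 with flag systems and with $\Psi$ in place of $\Phi$.

To forget $x$, repeatedly replace $(W,w)$ by all entries $(W^{ab},\,w+[\alpha(a)=b])$. Here $a,b$ are distinct flags of colour $x$, and we require $\lambda(a)\ne b$ unless they are the last two such flags.

In place of Lemma 7, apply Lemma 10 repeatedly until every system has at most $2t^2$ $\alpha$-edges. After every round of either procedure, number the flags of each system consecutively, and keep only the largest weight among identical systems.

Every system that arises has $O(t^2)$ flags, even after a join. So there are $2^{O(t^2\log t)}$ possible systems, and each node needs $O(t^2)$ rounds. The decomposition has $O(tn)$ nodes, where $t=2k+2$. The total time is $2^{O(k^2\log k)}n$. ∎
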